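\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\HH{\mathcal H}
\def\DD{\mathcal D}
\DeclareMathOperator{\dist}{dist}

\title[$SBV$ regularity of optimal transport maps]
{A sharp condition for the $SBV$ regularity\\ of optimal transport maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the optimal transport map between two densities bounded away from zero
and infinity is $SBV$ whenever the boundary of the target is covered by countably many
$C^{1,1}$ hypersurfaces and a set of $\sigma$-finite Hausdorff measure of dimension
$n-2+2^{2-n}$. We then construct optimal maps with a Cantor part, which show that this
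dimension is sharp for every $n\ge2$. We also show that a boundary of finite area
guarantees $SBV$ regularity in the plane, and in no higher dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega_1,\Omega_2\subset\R^n$, $n\ge2$, be bounded open sets. Let $f_1,f_2$ be
probability densities such that, for some constants $0<\lambda\le\Lambda$,
\begin{equation}\label{dens}
\lambda\le f_i\le\Lambda\quad\text{in }\Omega_i,\qquad
f_i=0\quad\text{outside }\Omega_i .
\end{equation}
By Brenier's theorem \cite{Br}, the optimal map from $f_1$ to $f_2$ for the quadratic
cost has the form $T=\nabla u$, with $u:\R^n\to\R$ convex and Lipschitz, and it is the
only gradient of a convex function that sends $f_1$ to $f_2$. Hence
$T\in BV(\Omega_1;\R^n)$, and its derivative splits as
\[
DT=D^aT+D^jT+D^cT
\]
into an absolutely continuous part, a jump part and a Cantor part. One says that $T$
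is $SBV$ if $D^cT=0$.

Which of these parts can occur depends on the shape of the target.
\begin{itemize}
\item \textit{Convex targets.} Caffarelli \cite{C92} proved that $T$ is locally
H\"older continuous, so it has no jumps. De Philippis and Figalli \cite{DF} excluded
the Cantor part by proving that $u\in W^{2,1}_{\rm loc}(\Omega_1)$.
\item \textit{Non-convex targets.} The map can be discontinuous even for smooth data
\cite{C92}. Figalli \cite{F} and Figalli and Kim \cite{FK} showed that it is a
homeomorphism outside a closed set of measure zero.
\end{itemize}

For non-convex targets jumps cannot be avoided, so the natural counterpart of
$W^{2,1}$ regularity is that $T$ be $SBV$. Partial regularity does not decide whether
this holds, since it gives no information on the measure carried by the exceptional
set. Some restriction on $\partial\Omega_2$ is needed. Indeed, if $G\subset(0,1)$ is
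open and dense with $|G|<1$, the optimal map between the uniform measures on $(0,1)^n$
and on $G\times(0,1)^{n-1}$ has a Cantor part. In this example, however, the boundary
of the target has positive volume.

In this paper we determine how large the rough part of $\partial\Omega_2$ has to be in
order to produce a Cantor part. The critical dimension is
\[
s_n:=n-2+2^{2-n},
\]
so that $s_2=1$, $s_3=3/2$ and $s_4=9/4$. Our first result is the following.

\begin{theorem}\label{sbv}
Assume \eqref{dens}, and suppose that
\[
\partial\Omega_2\subset Z\cup\bigcup_{k\ge1}\Sigma_k,
\]
where each $\Sigma_k$ is a $C^{1,1}$ hypersurface and $Z$ has $\sigma$-finite
$\HH^{s_n}$ measure. Then $T\in SBV(\Omega_1;\R^n)$.
\end{theorem}

Nothing is assumed on $\partial\Omega_1$ or on the structure of $Z$, and the densities
are only measurable. The second result shows that $s_n$ cannot be replaced by any
larger number.

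\begin{theorem}\label{example}
Let $Q=(0,1)^n$. There is a bounded open set $\Omega_2\subset\R^n$ of volume one such
that the optimal map from $\chi_Q$ to $\chi_{\Omega_2}$ has a nonzero Cantor part in
$Q$, and which has either one of the following properties, at our choice:
\begin{itemize}
\item[(a)] $(n\ge2)$ $\partial\Omega_2$ is covered by countably many smooth
hypersurfaces and a compact set of Hausdorff dimension $s_n$;
\item[(b)] $(n\ge3)$ $\HH^{n-1}(\partial\Omega_2)<\infty$.
\end{itemize}
\end{theorem}

Since $s_2=1$, the two theorems separate the plane from the other dimensions.

\begin{corollary}
Assume \eqref{dens}. If $n=2$ and $\HH^{n-1}(\partial\Omega_2)<\infty$, then $T$ is
$SBV$. This applies in particular to all Lipschitz domains and to all domains bounded
by a rectifiable Jordan curve. For every $n\ge3$, the condition
$\HH^{n-1}(\partial\Omega_2)<\infty$ does not imply that $T$ is $SBV$.
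\end{corollary}

Let us comment on these results and on their proofs.

Convex functions with $0\le\det D^2v\le1$ and singular Hessian were constructed by
Mooney \cite{M16}, and strictly convex ones by De Philippis and Tione \cite{DT}. No
positive lower bound on the density is required there. In Theorem \ref{example} both
densities are constant, and the main point is the size of $\partial\Omega_2$.

To prove Theorem \ref{sbv} we take the Legendre transform of $u$ in one variable and
use that its sections have unusually small volume. Gains of this kind, for the
restriction of $u$ to a subspace, appear in the work of Caffarelli \cite{C93} and
Mooney \cite{M15} on the set where $u$ is not strictly convex. We then count sections
at $n-1$ successive heights, and this iteration produces the exponent $s_n$. The count
at a single height adapts two ideas from convex geometry: Macbeath regions \cite{ELR},
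and the use of volume products to count caps, due to Arya, da Fonseca and Mount
\cite{AFM}.

Two questions are not decided here. The targets in Theorem \ref{example} are not
required to be connected, and we do not prove sharpness among connected targets.
Moreover, for $n\ge3$ we do not know whether $T$ is $SBV$ for every Lipschitz target.

Section \ref{sec:prel} collects the facts about convex functions that we need. Theorem
\ref{sbv} is proved in Section \ref{sec:sbv}, where it is deduced from Theorem
\ref{main}, a statement about arbitrary convex solutions of $\det D^2u\ge\lambda$. The
examples are constructed in Section \ref{sec:ex}.

\section{Properties of convex potentials and of their sections}\label{sec:prel}

We write $|E|$ for the Lebesgue measure of $E$, and $B_r(x)$ for the \emph{closed}
ball, with $B_r=B_r(0)$. Positive constants $c,C$ may change from line to line.

Let $u$ be convex, and let $\DD_u$ be the set where it is differentiable. We use the
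following standard facts, see \cite{AA,AFP}. The subdifferential $\partial u$ is upper
semicontinuous, so $\nabla u$ is continuous on $\DD_u$. The complement of $\DD_u$ has
$\sigma$-finite $\HH^{n-1}$ measure; it carries the jump part of $D^2u$ and is not
charged by the Cantor part. The total variation of $D^2u$ is at most $\Delta u$.
Finally, write $x=(x_1,x')$, and let $X\subset\DD_u$ be compact. Slicing along lines
parallel to $e_1$ gives
\begin{equation}\label{slice}
\partial_{11}u\,(X)=\big|\{(\partial_1u(x),x')\,:\ x\in X\}\big| .
\end{equation}

Inequalities for $\det D^2u$ are meant in the Alexandrov sense, that is, as
inequalities for the measure $E\mapsto|\partial u(E)|$. The next statement is well
known \cite{C92,FK}.

\begin{proposition}\label{brenier}
Assume \eqref{dens} and let $T=\nabla u$. Then $\det D^2u\ge\lambda/\Lambda$ in
$\Omega_1$. Moreover, $\det D^2u\le\Lambda/\lambda$ in every open set
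$V\subset\Omega_1$ such that $\partial u(V)\subset\Omega_2$.
\end{proposition}

Indeed, almost no slope belongs to the subdifferentials of two different points, so
$\int_Ef_1=\int_{\partial u(E)}f_2$ for every Borel set $E$.

The following theorem is due to De Philippis and Figalli \cite{DF} for strictly convex
solutions, and to Mooney \cite{M15} in general.

\begin{theorem}\label{W21}
If $u$ is convex and $0<\lambda\le\det D^2u\le\Lambda$ in an open ball $V$, then
$u\in W^{2,1}_{\rm loc}(V)$.
\end{theorem}

Let $\varphi:\R^d\to\R\cup\{+\infty\}$ be convex. By a \emph{section of height $h$} of
$\varphi$ we mean any set
\[
\{\varphi\le\ell+h\},\qquad\text{with $\ell$ affine and $\ell\le\varphi$}.
\]
The function $\ell$ need not touch $\varphi$. If $\varphi(x)<\infty$, we also consider
the symmetric convex set
\[
M_\varphi(x,h):=\{z\,:\ \varphi(x+z)+\varphi(x-z)\le2\varphi(x)+h\}.
\]
It does not change when an affine function is subtracted from $\varphi$. Hence, for
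every affine $\ell\le\varphi$,
\begin{equation}\label{mac}
(\varphi-\ell)(x+z)\le2(\varphi-\ell)(x)+h\qquad\forall\,z\in M_\varphi(x,h).
\end{equation}

We need three facts about a convex body $K\subset\R^d$. By John's lemma,
\begin{equation}\label{john}
|K-K|\le C(d)|K|,\qquad\text{and}\qquad |K||K^\circ|\ge c(d)\quad\text{if }K=-K,
\end{equation}
where $K^\circ$ is the polar body. By Steiner symmetrization, if $K$ contains a
segment of length $\tau$ parallel to $e_1$ and $\pi$ is the projection along $e_1$,
then
\begin{equation}\label{chord}
|K|\ge\frac{\tau}{d}\,\HH^{d-1}(\pi(K)).
\end{equation}

Lastly, let $u$ be convex with $\det D^2u\ge\lambda$ near a convex body
$K\subset\R^n$, and suppose that $0\le u-L\le h$ on $K$ for some affine $L$. Then
\begin{equation}\label{volume}
|K|\le C(n,\lambda)\,h^{n/2}.
\end{equation}
To see this, apply a volume preserving affine map so that
$B_R\subset K\subset B_{nR}$. Then $\partial(u-L)(B_{R/2})\subset B_{2h/R}$, which
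gives $\lambda R^n\le C(h/R)^n$.

\section{Proof of Theorem \ref{sbv}}\label{sec:sbv}

Theorem \ref{W21} takes care of the points that are mapped inside $\Omega_2$. For the
points that are mapped to $\partial\Omega_2$ only the lower bound on the determinant
is available, and we use the following result.

\begin{theorem}\label{main}
Let $u$ be convex, with $\det D^2u\ge\lambda>0$ in an open set $\Omega\subset\R^n$.
Let $Z\subset\R^n$ be either a Borel set with $\HH^{s_n}(Z)<\infty$, or a $C^{1,1}$
hypersurface. Then
\[
\Delta u\,\big(\{x\in\Omega\cap\DD_u\,:\ \nabla u(x)\in Z\}\big)=0 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{sbv} assuming Theorem \ref{main}]
The Cantor part of $D^2u$ in $\Omega_1$ is concentrated on $\Omega_1\cap\DD_u$. On
this set $\nabla u$ is continuous and belongs to $\Omega_2$ almost everywhere, so it
takes all its values in $\overline\Omega_2$.

If $\nabla u(x)\in\Omega_2$, then $\partial u(V)\subset\Omega_2$ for a small open ball
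$V$ around $x$. By Proposition \ref{brenier} and Theorem \ref{W21}, $D^2u$ is
absolutely continuous in $V$. The Cantor part is therefore concentrated on
$\{x\in\Omega_1\cap\DD_u:\nabla u(x)\in\partial\Omega_2\}$. By Proposition
\ref{brenier} and Theorem \ref{main}, this set is covered by countably many sets of
$\Delta u$-measure zero.
\end{proof}

We turn to Theorem \ref{main}. From now on
\[
d:=n-1,\qquad \alpha:=s_n-1=d-2+2^{1-d}.
\]
The first lemma bounds the number of sections needed to cover a set. The square root
in it arises because each section takes up either much room in space or much room
among the slopes.

\begin{lemma}\label{cover}
Let $W:\R^d\to\R$ be convex and $\rho$-Lipschitz, and let $h>0$, $0<\kappa\le1/2$. Let
$F\subset\R^d$, and let $G$ be a set of finite measure such that
\[
x+\kappa M_W(x,h)\subset G\qquad\forall\,x\in F.
\]
Then $F$ is covered by at most $C(d,\kappa)\big(|G|\rho^d/h^d\big)^{1/2}$ sections of
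$W$ of height $3h$.
\end{lemma}

\begin{proof}
For $x\in F$ choose $b_x\in\partial W(x)$, and let $\ell_x$ be the corresponding
supporting affine function. Denote by $W^*$ the Legendre transform of $W$, and set
\[
g_x(y):=W(x)+W^*(y)-x\cdot y\ge0,\qquad P_x:=\{g_x\le h\},\qquad M_x:=M_W(x,h).
\]
The set $P_x$ is convex, contains $b_x$, and lies in $B_\rho$.

\smallskip
\noindent\emph{Step one: $|M_x||P_x|\ge c(d)h^d$.}
Let $\varphi(z):=(W-\ell_x)(x+z)$ and $S:=\{\varphi\le h\}$. By convexity
$\frac12(S\cap-S)\subset M_x$. As $M_x$ has finite measure, $S\cap-S$ is a convex body.

If $y\in hS^\circ$, then $y\cdot z\le h+\varphi(z)$ for all $z$. This is clear for
$z\in S$, and for $z\notin S$ it follows from $hz/\varphi(z)\in S$. Hence
$b_x+hS^\circ\subset P_x$. Since $(S\cap-S)^\circ\subset S^\circ-S^\circ$, the claim
follows from \eqref{john}.

\smallskip
\noindent\emph{Step two: the points with $|M_x|\ge A$, where $A>0$ is chosen below.}
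Among these points select a maximal family $\{x_j\}$ for which the sets
$x_j+\kappa M_{x_j}$ are disjoint. It has at most $C|G|/A$ elements. For any $x\in F$
with $|M_x|\ge A$ there are $j$ and $z\in M_x$ such that
$x+\kappa z\in x_j+\kappa M_{x_j}$. Put $g:=W-\ell_{x_j}$. By \eqref{mac},
$g(x+\kappa z)\le h$ and $g(x-z)\le2g(x)+h$. By convexity,
\[
(1+\kappa)g(x)\le g(x+\kappa z)+\kappa g(x-z)\le(1+\kappa)h+2\kappa g(x).
\]
Thus $(W-\ell_{x_j})(x)\le3h$.

\smallskip
\noindent\emph{Step three: the points with $|M_x|<A$.}
For these points $|P_x|\ge ch^d/A$. Select among them a maximal family $\{x_j\}$ for
which the sets $\frac12(b_{x_j}+P_{x_j})\subset P_{x_j}$ are disjoint. It has at most
$C\rho^dA/h^d$ elements. For any $x\in F$ with $|M_x|<A$ there are $j$ and
$p\in P_{x_j}$ such that $q:=\frac12(b_{x_j}+p)\in P_x$. The affine function
\[
a(y):=W(x)-W(x_j)-(x-x_j)\cdot y
\]
equals $g_x-g_{x_j}$ wherever $W^*$ is finite. So $a(q)\le h$ and $a(p)\ge-h$, and
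\[
(W-\ell_{x_j})(x)=a(b_{x_j})=2a(q)-a(p)\le3h .
\]
The lemma follows by taking $A=(|G|h^d/\rho^d)^{1/2}$.
\end{proof}

In the next two lemmas $U$ is a continuous convex function on $B_2\subset\R^d$,
extended by $+\infty$ outside $B_2$, and $E\subset B_1\cap\DD_U$ is compact. We denote
by $\ell_x$ the tangent affine function of $U$ at $x\in E$. We assume that there are a
constant $m\ge1$ and a nondecreasing function $\omega:(0,\infty)\to(0,\infty)$ with
$\omega(0^+)=0$ such that
\begin{gather}
(U-\ell_x)(x+z)\le m|z|^2\qquad\text{for all $x\in E$, $|z|\le1$},\label{H1}\\
|S|\le\omega(h)\,h^{(d-1)/2}\qquad
\text{for every section $S$ of height $h$ that meets $E$}.\label{H2}
\end{gather}
We first estimate how much of $E$ can be sent into a small ball.

\begin{lemma}\label{balls}
Assume \eqref{H1} and \eqref{H2}. There is $C=C(d,m,\omega)$ such that
\begin{equation}\label{frostman}
\big|\{x\in E\,:\ \nabla U(x)\in B_r(y)\}\big|\le C\,\omega(7r)\,r^{\alpha}
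\qquad\forall\,y\in\R^d,\ 0<r\le1 .
\end{equation}
In particular, if $\HH^\alpha(\nabla U(E))<\infty$, then $|E|=0$.
\end{lemma}

\begin{proof}
Call $F$ the set in \eqref{frostman}. After subtracting a linear function we may
assume that $y=0$. Define
\[
W(x):=\min_{a\in B_2}\big\{U(a)+2r|x-a|\big\}.
\]
This function is convex and $2r$-Lipschitz on $\R^d$, and $W\le U$. For $x\in F$ we
have $\ell_x\le W$. Hence $W=U$ on $F$.

\smallskip
\noindent\emph{Step one: with $\kappa:=1/(4m)$,}
\begin{equation}\label{compare}
\kappa M_W(x,r\delta)\subset M_U(x,\delta^2)\qquad\forall\,x\in F,\ r\le\delta\le1 .
\end{equation}
Let $z\in M_W(x,r\delta)$, so that $(W-\ell_x)(x+z)\le r\delta$ by \eqref{mac}. Write
$x+z=a+b$, where $a$ is a minimizer in the definition of $W(x+z)$. Since
$|\nabla\ell_x|\le r$,
\[
(U-\ell_x)(a)+r|b|\le r\delta .
\]
Thus $(U-\ell_x)(a)\le\delta^2$ and $|b|\le\delta$. Now
$x+\kappa z=\kappa a+(1-\kappa)\big(x+\frac{\kappa}{1-\kappa}b\big)$, so convexity and
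\eqref{H1} give
\[
(U-\ell_x)(x+\kappa z)\le\kappa\delta^2+2m\kappa^2\delta^2\le\delta^2/2 .
\]
The same bound holds for $-z$, and \eqref{compare} follows.

\smallskip
\noindent\emph{Step two: the iteration.}
For $0\le i\le d$ set
\[
\delta_i:=r^{1-2^{-i}},\qquad N_i:=r^{-1+(i+1)2^{-i}} .
\]
Then $r\le\delta_i\le1$, $\delta_0=N_0=1$, and
\[
\delta_i^2=r\delta_{i-1},\qquad N_i^2=N_{i-1}/\delta_{i-1}.
\]
We construct sets $G_0,\dots,G_d$ such that
\begin{equation}\label{induct}
x+M_U(x,\delta_i^2)\subset G_i\quad\forall\,x\in F,\qquad
|G_i|\le CN_i\,\delta_i^{d-1}.
\end{equation}
For $i=0$ take $G_0=B_2$. Suppose that $G_{i-1}$ has been found. By \eqref{compare} we
can apply Lemma \ref{cover} with $h=r\delta_{i-1}=\delta_i^2$, $\rho=2r$ and
$G=G_{i-1}$. So $F$ is covered by at most
\[
C\big(|G_{i-1}|/\delta_{i-1}^d\big)^{1/2}\le C(N_{i-1}/\delta_{i-1})^{1/2}=CN_i
\]
sets $\{W\le\ell^j+3\delta_i^2\}$, with $\ell^j\le W\le U$ affine. We discard those
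that do not meet $F$, and put
\[
G_i:=\bigcup_j\{U\le\ell^j+7\delta_i^2\}.
\]
As $U=W$ on $F$, the inclusion in \eqref{induct} follows from \eqref{mac}. By
\eqref{H2},
\[
|G_i|\le C\omega(7\delta_i^2)\,N_i\,\delta_i^{d-1},
\]
which completes the induction. For $i=d$ we have $F\subset G_d$, $\delta_d^2\le r$ and
\[
N_d\,\delta_d^{d-1}=r^{-1+(d+1)2^{-d}+(d-1)(1-2^{-d})}=r^\alpha .
\]
This proves \eqref{frostman}.

Finally, suppose that $\HH^\alpha(\nabla U(E))<\infty$. For every $\eta\in(0,1)$ we
can cover $\nabla U(E)$ by balls of radii $r_k\le\eta$ with $\sum_kr_k^\alpha\le C$,
where $C$ does not depend on $\eta$. Then $|E|\le C\omega(7\eta)$, and we let
$\eta\to0$.
\end{proof}

For hypersurfaces we use a variant of Minty's parametrization of monotone graphs, see
\cite{AA}.

\begin{lemma}\label{surface}
Let $d\ge2$, and assume \eqref{H1} and \eqref{H2}. Suppose that $\nabla U(E)$ lies in
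the graph of a function $\gamma:\R^{d-1}\to\R$ with $L$-Lipschitz gradient. Then
$|E|=0$.
\end{lemma}

\begin{proof}
First, $\nabla U$ is injective on $E$. Indeed, let $x,\tilde x\in E$ have the same
gradient. For small $h$ the section $\{U\le\ell_x+h\}$ contains $\tilde x$ and the
ball of radius $\sqrt{h/m}$ around $x$. Its measure is thus at least
$c|x-\tilde x|h^{(d-1)/2}$, and \eqref{H2} forces $x=\tilde x$.

For $x=(x'',x_d)\in E$ write $\nabla U(x)=(\eta,\gamma(\eta))$, and set
\[
\zeta(x):=x''+x_d\nabla\gamma(\eta)+(L+1)\eta\in\R^{d-1}.
\]
Let $x,\tilde x\in E$. By the monotonicity of $\nabla U$, Taylor's formula and
$|x_d|,|\tilde x_d|\le1$,
\[
\begin{split}
0&\le(x''-\tilde x'')\cdot(\eta-\tilde\eta)
 +(x_d-\tilde x_d)\big(\gamma(\eta)-\gamma(\tilde\eta)\big)\\
&\le\big(x''+x_d\nabla\gamma(\eta)-\tilde x''-\tilde x_d\nabla\gamma(\tilde\eta)\big)
 \cdot(\eta-\tilde\eta)+L|\eta-\tilde\eta|^2\\
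&=\big(\zeta(x)-\zeta(\tilde x)\big)\cdot(\eta-\tilde\eta)-|\eta-\tilde\eta|^2 .
\end{split}
\]
Hence $\eta=Y(\zeta(x))$ for a Lipschitz map $Y$, which we extend to $\R^{d-1}$. In
particular $\zeta(x)$ determines $\nabla U(x)$, and therefore $x$. The compact set
$E':=\{(\zeta(x),x_d):x\in E\}$ thus meets each vertical line at most once, so
$|E'|=0$. But $E$ is the image of $E'$ under the locally Lipschitz map
\[
(\zeta,t)\mapsto\big(\zeta-t\nabla\gamma(Y(\zeta))-(L+1)Y(\zeta),\,t\big),
\]
and we conclude that $|E|=0$.
\end{proof}

It remains to check that the partial Legendre transforms of $u$ satisfy \eqref{H2}.

\begin{proof}[Proof of Theorem \ref{main}]
If $Z$ is a hypersurface, we split it into countably many small relatively open pieces
and treat each of them separately. After a rotation, we may then assume that no
coordinate vector is normal to $Z$ at any point.

In both cases it suffices to prove the statement for each measure $\partial_{ii}u$,
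and we take $i=1$. Let $Q_R:=[-R,R]\times B_R\subset\R\times\R^d$. The rescaling
$u\mapsto\rho^{-1}u(x_0+\rho\,\cdot)$ preserves the values of the gradient and only
changes $\lambda$. By inner regularity, we are reduced to showing that
$\partial_{11}u(X)=0$ whenever $Q_2\subset\Omega$, the set $X\subset Q_1\cap\DD_u$ is
compact, and $\nabla u(X)\subset Z$.

For $p\in\R$ define
\[
U_p(x'):=\min_{|t|\le2}\big\{u(t,x')-pt\big\}\quad(x'\in B_2),\qquad
E_p:=\{x'\,:\ x\in X,\ \partial_1u(x)=p\}.
\]
The function $U_p$ is convex and continuous, and $E_p$ is compact. By \eqref{slice},
\begin{equation}\label{fubini}
\partial_{11}u(X)=\int_\R|E_p|\,dp .
\end{equation}
Let $x\in X$ with $\partial_1u(x)=p$. The function $u(x_1,\cdot)-px_1$ touches $U_p$
from above at $x'$. So $U_p$ is differentiable at $x'$, and
$(p,\nabla U_p(x'))=\nabla u(x)$. Thus
\[
\nabla U_p(E_p)\subset Z_p:=\{y'\,:\ (p,y')\in Z\}.
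\]

Let $\tau(h)$ be the largest $\tau\in(0,1]$ such that
\[
u(x+\tau e_1)-u(x)-\tau\,\partial_1u(x)\le h\qquad\forall\,x\in X .
\]
By Dini's theorem the left hand side is $o(\tau)$, uniformly on $X$. Hence
$h/\tau(h)\to0$ as $h\to0$. Now let $S=\{U_p\le\ell+h\}$ be a section that meets
$E_p$. The affine function $L(x):=px_1+\ell(x')$ lies below $u$ on $Q_2$. Consider the
convex set
\[
K:=\{x\in Q_2\,:\ u(x)\le L(x)+2h\}.
\]
Its projection along $e_1$ contains $S$. There is $x\in X$ with $\partial_1u(x)=p$ and
$x'\in S$. At this point $u-L\le h$, so $K$ contains the segment from $x$ to
$x+\tau(h)e_1$. By \eqref{chord} and \eqref{volume},
\[
|S|\le\frac{n|K|}{\tau(h)}\le C\,\frac{h}{\tau(h)}\,h^{(d-1)/2}.
\]
This is \eqref{H2}, with $\omega(h)=C\sup_{h'\le h}h'/\tau(h')$.

By Alexandrov's theorem on second derivatives, almost all of $E_p$ is covered by
countably many compact subsets on which \eqref{H1} holds, each with its own constant
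$m$. If $\HH^{s_n}(Z)<\infty$, then $\HH^\alpha(Z_p)<\infty$ for almost every $p$ by
Eilenberg's inequality \cite[Theorem 7.7]{Mat}, and Lemma \ref{balls} gives $|E_p|=0$
for these $p$. This also covers $C^{1,1}$ curves when $n=2$, since $s_2=1$.

If $n\ge3$ and $Z$ is a hypersurface, each $Z_p$ is a $C^{1,1}$ hypersurface of $\R^d$
by the implicit function theorem. So it is a countable union of compact subsets of
rotated graphs as in Lemma \ref{surface}, and again $|E_p|=0$. In all cases
\eqref{fubini} gives $\partial_{11}u(X)=0$.
\end{proof}

\section{Proof of Theorem \ref{example}}\label{sec:ex}

We start from a function $\psi(x_1)+U(x')$, where $\psi''$ has a Cantor part carried
by a null set $\Gamma$, and $\nabla U$ takes its values in a small compact set $K$.
Away from $\{x_1\in\Gamma\}$ we cover its graph with quadratic polynomials of Hessian
determinant one.

The construction depends on a sequence $\sigma_k\in\{0,1,\dots,d\}$, $k\ge1$. It will
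be chosen at the end, and for now we only require that
\begin{equation}\label{idle}
\sigma_k=0\qquad\text{whenever $k$ is a perfect square.}
\end{equation}

Fix $i\in\{1,\dots,d\}$. Starting from $[0,1]$, we define a family of closed intervals
at each stage $k\ge1$. If $\sigma_k=i$, we \emph{shrink}: each interval is replaced by
the concentric one of a quarter of its length. Otherwise we \emph{split}: each
interval is replaced by its two halves. At stage $k$ there are $N^i_k$ intervals of a
common length $l^i_k$, and $l^i_k/N^i_k=4^{-k}$. Let $K^i_k$ be their union, and set
\[
K_k:=K^1_k\times\dots\times K^d_k,\qquad K:=\bigcap_kK_k .
\]
By \eqref{idle},
\begin{equation}\label{Ak}
A_k:=|K_k|=4^{-\#\{j\le k\,:\,\sigma_j\ne0\}}\ge4^{-k+\lfloor\sqrt k\rfloor}.
\end{equation}

Divide $[0,1]$ into $N^i_k$ equal parts. Let $g^i_k$ be the increasing function that
maps these parts affinely onto the intervals of stage $k$, and set
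\[
U_k(z):=\sum_{i=1}^d\int_0^{z_i}g^i_k,\qquad z\in[0,1]^d .
\]
The products of these closed parts are called the \emph{cells} of stage $k$. The
function $U_k$ is convex. On each cell it is a quadratic polynomial, with Hessian
determinant $A_k$ and gradient in $K_k$. On each part of stage $k$, the functions
$g^i_k$ and $g^i_{k+1}$ have the same mean and differ by at most $l^i_k$. Hence
$|U_{k+1}-U_k|\le d\,4^{-k}$, and $U_k$ converges to a convex Lipschitz function $U$
with
\begin{equation}\label{Uk}
|U-U_k|\le2d\,4^{-k}.
\end{equation}

\begin{proposition}\label{build}
Assume \eqref{idle}. There are a bounded open set $\Omega_2$ of volume one and a
number $R>0$ with the following properties, where $Z:=[-R,R]\times K$ and
$l_k:=\min_il^i_k$.
\begin{itemize}
\item[(i)] The optimal map from $\chi_Q$ to $\chi_{\Omega_2}$ has a nonzero Cantor
part in $Q$.
\item[(ii)] $\partial\Omega_2\setminus Z$ is covered by countably many smooth
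hypersurfaces.
\item[(iii)] $\HH^{n-1}(\partial\Omega_2\setminus Z)\le C\sum_{k\ge1}kA_k/l_k$.
\end{itemize}
\end{proposition}

\begin{proof}
We divide the proof into five steps.

\smallskip
\noindent\emph{Step one: the function $\psi$.}
Set $b_j:=2^{-j}$ and $\beta_j:=j^{-3}$. Let $k(j)$ be the least integer with
$4^{-k(j)}\le b_jj^{-4}$. Then $k(j)\ge j/2$, and \eqref{Ak} gives
$b_j/A_{k(j)}\le4j^4\,4^{-\lfloor\sqrt{j/2}\rfloor}$. So we can fix $j_0$ such that
\begin{equation}\label{error}
\frac{9b_j^2}{2A_{k(j)}}+2d\,4^{-k(j)}\le\frac{\beta_jb_j}{4}
\qquad\forall\,j\ge j_0 .
\end{equation}

Let
\[
\Gamma:=\Big\{\frac14+\sum_{m\ge1}\varepsilon_m2^{-2^m}\,:\
\varepsilon_m\in\{0,1\}\Big\}\subset(0,1).
\]
This compact set carries a probability measure $\mu$ without atoms. For every $j\ge1$
it is covered by $j$ intervals of length $b_j$. For $j>j_0$ define
\[
\mathcal T_j:=\{t\in b_j\Z\cap[0,1]\,:\ 4b_j\le\dist(t,\Gamma)\le11b_j\},
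\]
and define $\mathcal T_{j_0}$ in the same way without the upper bound. Then
$\#\mathcal T_j\le Cj$, and
\begin{equation}\label{whitney}
[0,1]\setminus\Gamma\subset\bigcup_{j\ge j_0}\ \bigcup_{t\in\mathcal T_j}
[t-b_j/2,\,t+b_j/2].
\end{equation}
Indeed, given $s\in[0,1]\setminus\Gamma$, take the least $j\ge j_0$ with
$\dist(s,\Gamma)\ge5b_j$, and a point of $b_j\Z$ closest to $s$. Since
$\sum_jj\beta_j<\infty$, there is a convex Lipschitz function $\psi:\R\to\R$ with
\[
\psi''=\mu+\sum_{j\ge j_0}\sum_{t\in\mathcal T_j}2\beta_j\,\delta_t ,
\]
where $\delta_t$ is the Dirac mass at $t$. Note that $\psi''$ has no atoms in
$\Gamma$. We set $w(x):=\psi(x_1)+U(x')$.

\smallskip
\noindent\emph{Step two: the potential.}
Fix $j\ge j_0$ and $t\in\mathcal T_j$, and write $b,\beta,k$ for $b_j,\beta_j,k(j)$.
Let $L$ be the affine function that agrees with $\psi$ at $t\pm b$, and set
\[
P_{j,t}(x):=L(x_1)+\frac{(x_1-t)^2}{2A_k}+U_k(x').
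\]
The function $\psi(s)-L(s)-\beta(|s-t|-b)$ is convex and vanishes at $t\pm b$. So it
is nonpositive between these points and nonnegative elsewhere. Together with
\eqref{Uk} and \eqref{error}, this gives
\begin{equation}\label{bump}
P_{j,t}>w\ \text{ if }|x_1-t|\le b/2,\qquad
P_{j,t}<w\ \text{ if }2b\le|x_1-t|\le3b .
\end{equation}
Let $w_{j,t}$ be equal to $\max\{w,P_{j,t}\}$ where $|x_1-t|\le2b$, and to $w$ on the
rest of $\overline Q$. By \eqref{bump} it is locally convex, hence convex. By
\eqref{error} its Lipschitz constant is bounded by some $R$ independent of $j$ and
$t$. Therefore
\[
u:=\sup_{j,t}w_{j,t}
\]
is convex and $R$-Lipschitz on $\overline Q$, and it extends to such a function on
$\R^n$.

A \emph{box of level $j$} is a product $B=([t-2b_j,t+2b_j]\cap[0,1])\times I$, where
$t\in\mathcal T_j$ and $I$ is a cell of stage $k(j)$. On $B$ the function $P_{j,t}$ is
a convex quadratic polynomial $q_B$, with diagonal Hessian and $\det D^2q_B=1$. The
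boxes do not meet $\{x_1\in\Gamma\}$, and they are locally finite outside this set. By
\eqref{whitney} and \eqref{bump}, for $x\in\overline Q$ we have
\begin{equation}\label{umax}
u(x)=\max_{B\ni x}q_B(x)\ \text{ if }x_1\notin\Gamma,\qquad
u(x)=w(x)\ \text{ if }x_1\in\Gamma .
\end{equation}

\smallskip
\noindent\emph{Step three: the target.}
For a box $B$, let $\mathcal N_B$ be the union of $\partial B$ and of the sets
$B\cap\{q_B=q_{B'}\}$, where $B'$ ranges over the finitely many boxes that meet $B$
and have $q_{B'}\not\equiv q_B$. This is a compact set covered by finitely many smooth
hypersurfaces, because the singular points of a quadric lie in a hyperplane. Put
\[
V_B:=\{x\in B\setminus\mathcal N_B\,:\ u(x)=q_B(x)\},\qquad V:=\bigcup_BV_B .
\]
By \eqref{umax}, $u=q_B$ near each point of $V_B$. So $V$ is open, and it has full
measure in $Q$.

On $V$ the function $u$ is smooth and $\det D^2u=1$. Moreover $\nabla u$ is injective
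there, since a convex function is affine between two points with the same gradient.
Hence
\[
\Omega_2:=\nabla u(V)
\]
is a bounded open set of volume one, and $\nabla u$ sends $\chi_Q$ to
$\chi_{\Omega_2}$. By Brenier's theorem it is the optimal map.

\smallskip
\noindent\emph{Step four: proof of} (i).
Fix $s\in\Gamma$. If $t\in\mathcal T_j$ and $|x_1-t|\le2b_j$, then
$2b_j\le|x_1-s|$. Since $L-\psi\le b_j\psi''([t-b_j,t+b_j])$, we get from \eqref{Uk}
and \eqref{error} that
\[
(P_{j,t}-w)(x)\le2b_j\,\psi''\big([t-b_j,t+b_j]\big)
\le|x_1-s|\,\psi''\big(B_{3|x_1-s|}(s)\big).
\]
As $\psi''(\{s\})=0$, it follows that $0\le u(x)-w(x)\le o(|x_1-s|)$ as $x_1\to s$,
uniformly in $x'$.

Let $F\subset(0,1)^d\cap\DD_U$ be a compact set of positive measure, and put
$X:=\Gamma\times F$. By the last estimate, $u$ is differentiable on $X$ and
$\partial_1u(x)=\psi'(x_1)$ there. Then \eqref{slice} gives
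\[
\partial_{11}u(X)=|\psi'(\Gamma)|\,|F|=\psi''(\Gamma)\,|F|=|F|>0 .
\]
Since $|X|=0$ and $X\subset\DD_u$, this mass belongs to the Cantor part.

\smallskip
\noindent\emph{Step five: proof of} (ii) \emph{and} (iii).
We claim that
\begin{equation}\label{bdry}
\partial\Omega_2\subset Z\cup\bigcup_B\nabla q_B(\mathcal N_B).
\end{equation}
Let $y\in\partial\Omega_2$, and write $y=\lim\nabla u(x^m)$ with $x^m\in V_{B^m}$.
Suppose first that the levels of the boxes $B^m$ are unbounded. Since
$\nabla q_B(B)\subset\R\times K_{k(j)}$ for a box of level $j$, we get $y\in Z$.
Otherwise, along a subsequence, $B^m=B$ is fixed and $x^m\to x\in B$. Then
$u(x)=q_B(x)$ and $y=\nabla q_B(x)$. As $y\notin\Omega_2$, we must have
$x\in\mathcal N_B$. This proves \eqref{bdry}. Since $\nabla q_B$ is an invertible
affine map, (ii) follows.

If two boxes of levels $j<j'$ meet at $x$, then
$2b_j\le\dist(x_1,\Gamma)\le13b_{j'}$. So $j'-j\le2$ and $k(j')-k(j)\le C$, and each
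box meets a bounded number of other boxes.

Let $B$ have level $j$, and let $k=k(j)$. The set $\nabla q_B(B)$ is a coordinate box.
Its first side is at most $4b_j/A_k\le1$, and the others are $l^1_k,\dots,l^d_k$. The
set $\nabla q_B(\mathcal N_B)$ consists of the boundary of this box and of its
intersections with a bounded number of quadrics. A line crosses a quadric
transversally at most twice, so by projecting onto the coordinate hyperplanes we
obtain
\[
\HH^{n-1}\big(\nabla q_B(\mathcal N_B)\big)\le C\,l^1_k\cdots l^d_k/l_k .
\]
Summing over the cells and over $t\in\mathcal T_j$, the boxes of level $j$ contribute
at most $CjA_k/l_k$. Finally $j\le2k(j)$, and each value of $k(j)$ is taken at most
twice. This gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
To obtain (a) we shrink the coordinates one after the other, for long stretches of
stages, so that all of them reach about the same length. Let $H_m:=2^{d+m^2}$ for
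$m\ge0$. Given $m\ge1$, write $H=H_m$ and
\[
\theta_i:=2H(1-2^{-i}),\qquad 0\le i\le d .
\]
Set $\sigma_k:=i$ if $k$ is not a perfect square, $k>2H_{m-1}$, and
$\theta_{i-1}<k\le\theta_i$. Do this for all $m\ge1$ and $1\le i\le d$, and set all
the remaining $\sigma_k$ equal to $0$.

Let $m\to\infty$ and $r:=4^{-H}$. Up to stage $\theta_i$, the $i$-th coordinate is
split $\theta_{i-1}+o(H)$ times and shrunk $\theta_i-\theta_{i-1}+o(H)$ times. Since
$\theta_i-\theta_{i-1}/2=H$, we find
\[
l^i_{\theta_i}=r^{1+o(1)},\qquad
N^i_{\theta_i}=2^{\theta_{i-1}+o(H)}=r^{-(1-2^{1-i})+o(1)}.
\]
Now $K\subset K^1_{\theta_1}\times\dots\times K^d_{\theta_d}$, and
$\sum_{i=1}^d(1-2^{1-i})=s_n-1$. Hence $Z$ is covered by $r^{-s_n+o(1)}$ cubes of side
$r$, and its Hausdorff dimension is at most $s_n$. It cannot be smaller, by
Proposition \ref{build}(i)--(ii) and Theorem \ref{sbv}. This proves (a).

To obtain (b) we shrink the coordinates in turn. Let $d\ge2$. For $k$ not a perfect
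square, let $\sigma_k\in\{1,\dots,d\}$ be congruent to $k$ modulo $d$. Then
$A_k=4^{-k+\lfloor\sqrt k\rfloor}$ and $l_k\ge2^{-k-k/d-1}$, so
\[
A_k/l_k\le2^{\,1+2\sqrt k-k(1-1/d)} .
\]
By Proposition \ref{build}(iii), $\HH^{n-1}(\partial\Omega_2\setminus Z)<\infty$.
Moreover $Z$ is covered by $CA_kl_k^{-n}$ cubes of side $l_k$, so that
$\HH^{n-1}(Z)\le C\liminf_kA_k/l_k=0$. This proves (b).
\end{proof}

\end{document}
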